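\documentclass{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\zb}{\bar z}

\title{Asymptotic enumeration of graphs with no $K_5$ minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the number of labelled graphs on $n$ vertices with no $K_5$ minor is asymptotically $g\cdot n^{-7/2}\gamma^n n!$, where $g>0$ and $\gamma\approx 27.79$ are analytically defined constants. We obtain estimates of the same shape for connected, 2-connected and 3-connected graphs, and limit laws for the numbers of edges and components. The difficulty is that Wagner's description of these graphs uses 3-sums, which are not unique. We reduce the problem to counting 3-connected planar graphs with marked triangular faces, and find their generating function explicitly. Following the method of Drmota, Gim\'enez and Noy for the degree distribution in planar graphs, we introduce the additional variable at the level of bipartite maps and then carry it through a sequence of critical compositions.
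\end{abstract}

\section{Introduction}

Graphs are finite and simple, and we count them with labelled vertices. Maps are unlabelled and may have multiple edges. A graph is \emph{$K_5$-minor-free} if none of its subgraphs can be contracted to $K_5$. Planar graphs are defined by the two excluded minors $K_5$ and $K_{3,3}$, and dropping either exclusion gives a larger class whose structure has been known since the work of Wagner \cite{wagner}.

Gim\'enez and Noy \cite{gn}, building on Bender, Gao and Wormald \cite{bgw}, found the asymptotic number of planar graphs. Gerke, Gim\'enez, Noy and Wei{\ss}l \cite{k33} did the same for $K_{3,3}$-minor-free graphs, where the only new 3-connected graph is $K_5$. Gim\'enez, Noy and Ru\'e \cite{gnr} then gave a general scheme, which requires the generating function of the 3-connected members of the class. For $K_5$-minor-free graphs this generating function was missing. It follows from \cite{nstw,msw} that, if $g_n$ is the number of these graphs on $n$ vertices, then $(g_n/n!)^{1/n}$ has a finite limit. As far as we know, neither the limit nor the subexponential behaviour had been determined.

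Our main result, Theorem \ref{th:main}, is the estimate
$$
 g_n\sim g\cdot n^{-7/2}\gamma^n\, n!,\qquad \gamma\approx 27.79,
$$
together with its analogues for connected, 2-connected and 3-connected graphs. In Theorem \ref{th:laws} we deduce that the number of edges of a random $K_5$-minor-free graph is asymptotically normal, and that the number of components, minus one, is asymptotically Poisson.

The strategy comes from the paper of Drmota, Gim\'enez and Noy \cite{dgn} on vertex degrees. They refine the enumeration of 3-connected planar graphs by adding a variable to the derivation of Mullin and Schellenberg \cite{ms} through quadrangulations. They then transport singular expansions of exponent $3/2$ to networks, blocks and connected graphs. Their variable records the degree of the root. Ours records triangular faces at which a 3-sum is to be performed, and these become hexagons among the quadrangles. Substituting a suitable series for the new variable performs the 3-sums and adds one more composition to the chain.

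The paper is organized as follows. Section \ref{sec:prelim} recalls the standard equations and proves a lemma on critical compositions. In Section \ref{sec:dec} we cut a 3-connected graph only at those triples of vertices that leave at least three components, which restores uniqueness. Such triples were used for algorithmic purposes by K\'ezdy and McGuinness \cite{km} and by Datta, Nimbhorkar, Thierauf and Wagner \cite{dntw}; see \cite{cgw,ck} for general decompositions of 3-connected graphs. The structural facts in that section are thus essentially known, and we prove them in the form needed for counting.

In Section \ref{sec:maps} we count 3-connected planar graphs with marked triangles. We remove short cycles from bipartite maps by tuning the face weights, an idea taken from Bouttier and Guitter \cite{bg}, which we need with different weights for the two vertex colours. Section \ref{sec:asympt} contains the singularity analysis. Its main point is that no branch point occurs in any of the three compositions.

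Table \ref{tab} compares the growth constants. The last row comes from a numerical solution of the equations in the appendix. No proof depends on these approximations.

\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
 & all, or connected & 2-connected & 3-connected\\
\hline
Planar \cite{bgw,gn} & 27.227 & 26.184 & 21.049\\
No $K_{3,3}$ minor \cite{k33} & 27.229 & 26.187 & 21.049\\
No $K_5$ minor & 27.79 & 26.75 & 21.60\\
\hline
\end{tabular}
\caption{Approximate growth constants.}\label{tab}
\end{table}

\section{Preliminaries}\label{sec:prelim}

Let $G(x,y)$, $C(x,y)$, $B(x,y)$ and $K(x,y)$ be the exponential generating functions (GFs) of arbitrary, connected, 2-connected and 3-connected $K_5$-minor-free graphs, where $x$ marks vertices and $y$ marks edges. A single edge counts as 2-connected, and a 3-connected graph has at least four vertices. Variables used as subscripts denote partial derivatives.

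Since $K_5$ is 3-connected, a graph is $K_5$-minor-free if and only if its 3-connected components are. For any class with this property we have \cite{walsh}, \cite[Section 2]{gnr}
\begin{equation}\label{eq:GC}
 G=e^{C},\qquad F=x\,e^{B_x(F,y)},\quad\hbox{where } F=xC_x,
\end{equation}
and
\begin{equation}\label{eq:BD}
 B_y=\frac{x^2}{2}\,\frac{1+D}{1+y},\qquad
 D=(1+y)\exp\left(\frac{xD^2}{1+xD}+\frac{2}{x^2}K_z(x,D)\right)-1.
\end{equation}
Here $D(x,y)$ is the GF of networks, and we call the second variable of $K$ by the name $z$. The term $2K_z(x,D)/x^2$ counts a subfamily of the networks, so it converges wherever $D$ does.

We use the following terminology for singularities; see \cite{drmota,fs} for background. Let $f(x,y)=\sum f_n(y)x^n$, where the $f_n$ are polynomials with non-negative coefficients in one or several parameters $y$. Let $y_0$ be positive and $\alpha\in\{1/2,3/2,5/2\}$. We say that $f$ has \emph{type $\alpha$} at $y_0$, with \emph{radius} $\rho(y)$, if $\rho$ is analytic at $y_0$ and positive for real $y$, and two conditions hold. First, for some $\varepsilon>0$ and all complex $y$ near $y_0$, the series continues analytically to $|x|<\rho(y_0)+\varepsilon$, $x/\rho(y)\notin[1,\infty)$. Secondly, near $(\rho(y_0),y_0)$,
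$$
 f(x,y)=g(x,y)+h(x,y)\left(1-\frac{x}{\rho(y)}\right)^{\alpha},
$$
with $g,h$ analytic and $h\ne0$. The transfer theorem then gives, uniformly for $y$ near $y_0$,
\begin{equation}\label{eq:transfer}
 f_n(y)=\frac{h(\rho(y),y)}{\Gamma(-\alpha)}\,n^{-\alpha-1}\rho(y)^{-n}\left(1+O(1/n)\right).
\end{equation}

Differentiation in $x$ lowers the exponent by one, and integration raises it by one. The same holds for a parameter $y$ with $\rho_y<0$, since $1-x/\rho(y)$ is then a non-vanishing analytic multiple of $Y(x)-y$ for an analytic function $Y$. When we recover $f$ from $f_y$, we integrate from a point $y_1$ slightly below $y_0$, and we need $f(x,y_1)$ to be analytic for $|x|<\rho(y_1)$.

The next lemma is a variant of the result on implicit equations used in \cite[Section 6.2]{dgn}.

\begin{lem}\label{le:comp}
Let $v(x,y)$ be a series as above, with one parameter, such that $v=\Psi(x,y,v)$ and $v_1(y_0),v_2(y_0)>0$. Suppose that $v(x,y_0)$ has radius of convergence $x_0\in(0,\infty)$ and that $v^*=v(x_0,y_0)$ is finite. Put $P=(x_0,y_0,v^*)$ and assume the following.
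\begin{enumerate}[(a)]
\item $\Psi$ is analytic at every point $(x,y_0,v)$ with $|x|\le x_0$ and $|v|<v^*$.
\item Either $\Psi$ is analytic at $P$, or $\Psi=g+h\Delta^{3/2}$ near $P$, where $g,h,\Delta$ are real analytic and satisfy $h\neq0$, $\Delta=0$, $\Delta_x\le0$, $\Delta_y\le0$, $\Delta_v<0$ at $P$.
\item $\Psi_x(P)>0$, $\Psi_y(P)>0$, and $|\Psi_v(x,y_0,v(x,y_0))|<1$ for $|x|\le x_0$.
\end{enumerate}
Then the second alternative in (b) holds, and $v$ has type $3/2$ at $y_0$, with a radius $\rho(y)$ such that $\rho'(y_0)<0$. Moreover $\Delta(x,y,v(x,y))^{1/2}$ is an analytic function of $y$ and $X=\sqrt{1-x/\rho(y)}$ that vanishes for $X=0$.
\end{lem}

\begin{proof}
If $|x|\le x_0$ and $x\ne x_0$, then $|v(x,y_0)|<v^*$, because two consecutive coefficients are positive. By (a), (c) and the implicit function theorem, $v$ is analytic in both variables at $(x,y_0)$. If $\Psi$ were analytic at $P$, this would also hold at $x_0$, which is impossible.

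Consider the system
$$
 v=g(x,y,v)+h(x,y,v)W^3,\qquad \Delta(x,y,v)=W^2
$$
in the unknowns $x,v$. At $P$ we have
$$
 \delta_x:=\Delta_x+\frac{\Delta_v\,g_x}{1-g_v}<0,\qquad
 \delta_y:=\Delta_y+\frac{\Delta_v\,g_y}{1-g_v}<0.
$$
The first inequality shows that the Jacobian is non-zero. Hence there is a unique local solution, analytic in $(W,y)$, and it satisfies
$$
 x=\rho(y)-a(y)W^2+O(W^3),\qquad a(y_0)=-1/\delta_x>0,\qquad \rho'(y_0)=-\delta_y/\delta_x<0.
$$
So $W$ is $X$ times a non-vanishing analytic function of $(X,y)$, and $v$ is analytic in $(X,y)$. By uniqueness, this solution agrees with the given series for real $x$ slightly below $x_0$ and real $y$ close enough to $y_0$, so it is its continuation.

Let $\hat v(x,y)$ be the analytic solution of $\hat v=g(x,y,\hat v)$ near $P$. Then $v-\hat v$ is $hW^3$ times a non-vanishing analytic function of $(X,y)$. Separating even and odd powers of $X$ gives the required representation. The continuation to a slit disc follows by compactness.
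\end{proof}

In our three applications $\Psi_v$ vanishes at $x=0$, so $x_0>0$ by the implicit function theorem.

\section{Decomposition of 3-connected graphs}\label{sec:dec}

Let $V_8$ be the 8-cycle with its four long diagonals. It is 3-connected, non-planar and $K_5$-minor-free, and it has 16 automorphisms. Wagner's theorem \cite{wagner}, \cite[Section 7.3]{diestel} states that every edge-maximal $K_5$-minor-free graph with at least four vertices can be built from planar triangulations and copies of $V_8$ by recursively pasting along triangles and edges. Conversely, such pasting never creates a $K_5$ minor. We also recall that a triangle of a 3-connected planar graph bounds a face if and only if it is non-separating.

\subsection{Junctions}

In this subsection and the next, $G$ denotes a 3-connected graph. Let $S$ be a set of three vertices such that $G-S$ is disconnected. Each component $U$ of $G-S$ is adjacent to all of $S$. The \emph{side} $G_U$ is the graph induced by $U\cup S$, with $S$ completed to a triangle. We call $S$ a \emph{junction} if it has at least three sides. A junction gives a $K_{3,3}$ minor, so planar graphs have none.

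\begin{lem}\label{le:sides}
With this notation the following hold.
\begin{enumerate}[(i)]
\item Each side is 3-connected.
\item If $S'\ne S$ is a set of three vertices of $G_U$, then $G-S'$ and $G_U-S'$ have the same number of components.
\item If $S$ is a junction, then each side is a minor of $G$.
\item If $S$ is a junction and $G\neq K_{3,3}$, then every other junction lies in a side of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If at most two vertices separate $G_U$, then some resulting component misses the clique $S$. The same vertices cut it off in $G$.

(ii) The non-empty set $S\setminus S'$ is a clique of $G_U-S'$. Together with the vertices outside $G_U$, it spans a connected subgraph of $G-S'$. Contracting these two connected subgraphs gives the same graph.

(iii) Contract two other components of $G-S$ onto two different vertices of $S$.

(iv) Suppose a junction $S'$ meets two components of $G-S$. Every component of $G-S'$ is adjacent to all of $S'$, so it contains a vertex of $S$. Hence $S\cap S'=\emptyset$, and $G-S'$ has three components, each containing one vertex of $S$. The same argument now applies with $S$ and $S'$ exchanged. If $U$ and $U'$ are components of $G-S$ and $G-S'$, then $U\cap U'$ has at most two outside neighbours, namely those in $S\cap U'$ and $S'\cap U$. Thus $U\cap U'$ is empty. Therefore $V(G)=S\cup S'$ and $G=K_{3,3}$.
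\end{proof}

\begin{lem}\label{le:nojunction}
A 3-connected $K_5$-minor-free graph has no junction if and only if it is planar or $V_8$.
\end{lem}

\begin{proof}
A junction in a cubic graph leaves three components, each attached by three edges and hence of odd order. In $V_8$ the orders would be $1,1,3$, and the last component would be a triangle. But $V_8$ has no triangles.

Conversely, let $G$ have no junction, and extend it to an edge-maximal $K_5$-minor-free graph $G^*$. If a 3-connected graph is pasted from two smaller graphs as in Wagner's theorem, then they share a triangle and are both 3-connected. So either $G^*=V_8$, and then $G=V_8$, or $G^*$ is built from triangulations by pasting along triangles.

We show by induction that, in the latter case, every 3-connected spanning subgraph $G$ without junctions is planar. This is clear if $G^*$ is a triangulation. Otherwise $G^*$ is pasted from $G_1^*$ and $G_2^*$ along a triangle $S$. Then $S$ has exactly two sides in $G$, and they are spanning subgraphs of $G_1^*$ and $G_2^*$. By Lemma \ref{le:sides} they are 3-connected and have no junction, so they are planar. The triangle $S$ is non-separating, and hence facial, in both. Gluing the two embeddings shows that $G$ is planar.
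\end{proof}

\subsection{Assemblies}

Consider a finite tree with two kinds of nodes: \emph{pieces}, which are 3-connected planar graphs, and \emph{triples}, which are sets of three vertices. We require the following.
\begin{itemize}
\item Each edge of the tree joins a piece to a triple that is a facial triangle of it, and different triples adjacent to a piece are different faces.
\item Each triple is adjacent to at least three pieces.
\item The nodes containing any given vertex form a subtree.
\end{itemize}
These conditions imply that no two triples of the tree are equal as sets. An \emph{assembly} is such a tree together with any set of \emph{deleted} edges, each having both ends in a common triple. Its graph is the union of the pieces minus the deleted edges.

\begin{lem}\label{le:assembly}
The graphs of assemblies are exactly the 3-connected $K_5$-minor-free graphs other than $V_8$. Each of them has one assembly, except for $K_{3,3}$, which has two.
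\end{lem}

\begin{proof}
We first prove, by induction on the number of triples, that the graph $G$ of an assembly is 3-connected and $K_5$-minor-free, that each triple is a junction, and that a facial triangle of a piece which is not a triple does not separate $G$. This is clear if there are no triples.

Otherwise remove any triple $S$ from the tree and restore the edges inside $S$. We obtain $k\ge3$ assemblies, whose graphs $G_1,\dots,G_k$ meet pairwise in $S$. By induction each $G_i$ is 3-connected and $K_5$-minor-free, and $G_i-S$ is connected. So $G$ is $K_5$-minor-free. If two vertices are removed from $G$, then some $G_i-S$ is untouched and connects the remaining vertices of $S$, while every other vertex still reaches $S$ within its own $G_j$. Hence $G$ is 3-connected, and $S$ is a junction with sides $G_1,\dots,G_k$. The assertion on facial triangles follows from Lemma \ref{le:sides}(ii). Also $G\neq V_8$, by Lemma \ref{le:nojunction}.

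Now let $G\ne V_8$ be 3-connected and $K_5$-minor-free. We count its assemblies by induction on the number of vertices, showing at the same time that, unless $G=K_{3,3}$, every junction is a triple of every assembly. If $G$ has no junction, then it is planar and its only assembly is a single piece.

Let $S$ be a junction. Its sides are smaller, 3-connected and $K_5$-minor-free, and they contain a triangle. So each has a unique assembly. In that assembly the triangle $S$ lies in a piece, because pairwise intersecting subtrees have a common node. Since $S$ does not separate the side, it is not a triple, and so this piece is unique. Applying Lemma \ref{le:sides}(ii) successively at the triples adjacent to the piece, we see that $S$ does not separate the piece and is therefore facial. Join these pieces to a new node $S$, and delete the edges inside $S$ that are absent from $G$. This gives an assembly of $G$. By the first part of the proof, it is the only one having $S$ as a triple.

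For $K_{3,3}$ we obtain two assemblies, one for each colour class, each with three pieces $K_4$. For any other $G$ with a junction, an assembly must have some triple $S_0$. By Lemma \ref{le:sides}(iv) and (ii), every other junction is a junction of a side of $S_0$, and so is a triple by induction. In particular $S$ is a triple of every assembly, which proves uniqueness.
\end{proof}

\subsection{Generating functions}

From now on we write $\zb=1+z$. A \emph{marked graph} is a 3-connected planar graph with a set of \emph{marked} triangular faces and a set of \emph{solid} edges, such that every edge lying on no marked face is solid. Let $T(x,z,t)$ be the exponential GF of marked graphs, where $x,z,t$ mark vertices, solid edges and marked faces. Thus an edge has total weight $\zb$ if it lies on a marked face, and weight $z$ otherwise. The series
\begin{equation}\label{eq:Phi}
 \Phi(x,z,t)=\frac{6\,T_t(x,z,t)}{x^3\zb^3}
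\end{equation}
counts marked graphs with a distinguished marked face whose vertices are ordered and unlabelled, where this face and its vertices and edges carry no weight. Its coefficients are non-negative.

\begin{thm}\label{th:K}
Let $A=A(x,z)$ and $t=t(x,z)$ be the power series defined by
\begin{equation}\label{eq:A}
 A=\Phi(x,z,t),\qquad t=e^A-1-A,
\end{equation}
and let $E=t-A^2/2-At$. Then
\begin{equation}\label{eq:K}
 K(x,z)=T(x,z,t)+\frac{x^3\zb^3}{6}E-\frac{x^6z^9}{72}+\frac{x^8z^{12}}{16}.
\end{equation}
\end{thm}

\begin{proof}
Summing over the sets of deleted edges gives weight $\zb$ to each edge contained in a triple, and weight $z$ to the other edges. The nodes containing both ends of an edge form a subtree. Once the tree is rooted, we charge the edge to the top node of this subtree.

Let $A$ count the structures that hang from a triple through one of its pieces, with no weight on the vertices and edges of the triple. Such a structure is a piece with a distinguished face, together with a set of at least two structures of the same kind at each other marked face. This gives (\ref{eq:A}), which determines $A$ because $\Phi=O(x)$.

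Assemblies with a distinguished piece, triple or tree edge are counted, respectively, by
$$
 T(x,z,t),\qquad \frac{x^3\zb^3}{6}\left(t-\frac{A^2}{2}\right),\qquad \frac{x^3\zb^3}{6}At.
$$
A tree has one more node than it has edges, so the first two series minus the third count each assembly once. This is the dissymmetry argument, used for graph decompositions in \cite{cfks}. By Lemma \ref{le:assembly} it remains to subtract $K_{3,3}$ once and to add $V_8$.
\end{proof}

Since $dE=-A\,dt$ and $T_t=x^3\zb^3A/6$, differentiating (\ref{eq:K}) gives
\begin{align}
 K_z&=T_z+\frac{x^3\zb^2}{2}E-\frac{x^6z^8}{8}+\frac{3x^8z^{11}}{4},\label{eq:Kz}\\
 K_{zz}&=T_{zz}+\frac{x^3\zb^3}{6}\,\Phi_z\,t_z+x^3\zb E-x^6z^7+\frac{33x^8z^{10}}{4}.\label{eq:Kzz}
\end{align}
The partial derivatives of $T$ and $\Phi$ are evaluated at $(x,z,t(x,z))$.

\paragraph{Remark.} By (\ref{eq:K}), the non-planar graphs on six vertices contribute $x^6z^9(\zb^3/36-1/72)$, which gives 150 graphs. These are the ten labelled copies of $K_{3,3}$, with edges added inside at most one colour class.

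\section{Bipartite maps and marked planar graphs}\label{sec:maps}

Our next aim is to compute $T$. The maps in this section are planar and properly coloured black and white. Faces of degree four and six are called quadrangles and hexagons.

\subsection{Irreducible maps}

A map on the sphere is \emph{irreducible} if it is simple, all its faces are quadrangles or hexagons, and every 4-cycle is the boundary of a quadrangle. Without hexagons, the next lemma is the classical correspondence used in \cite{ms}.

\begin{lem}\label{le:bij}
Marked graphs embedded in the sphere are in bijection with irreducible maps having at least four black vertices. Vertices, solid edges and marked faces correspond to black vertices, quadrangles and hexagons.
\end{lem}

\begin{proof}
Let $H$ be a marked graph. Consider an edge lying on $j$ marked faces, and put $\epsilon=1$ if it is solid and $\epsilon=0$ if not. Replace it by a bundle of $j+\epsilon$ parallel edges: one along each marked face, and $\epsilon$ solid edges bordering no marked face. Call the result $H'$. Place a white vertex in each unmarked face of $H'$, including the digons, join it to the corners of that face, and erase the edges of $H'$. We obtain a simple map $Q$ with a quadrangle for each solid edge and a hexagon for each marked face.

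A 4-cycle of $Q$ consists of two vertices $a,b$ of $H$ and two unmarked faces of $H'$ containing both. Since $H$ is 3-connected, $ab$ is an edge and both faces are incident with its bundle. Exactly $1+\epsilon$ unmarked faces are incident with the bundle. So $ab$ is solid and the cycle bounds its quadrangle. Thus $Q$ is irreducible.

Conversely, let $Q$ be irreducible with at least four black vertices. It contains no $K_{2,3}$, since otherwise all three 4-cycles would be facial and $Q=K_{2,3}$. A face boundary that is not a cycle would be a tree, or a 4-cycle with a pendant edge. In both cases it would be all of $Q$, which again leaves too few black vertices. So all faces are bounded by cycles.

Draw the black diagonal of each quadrangle as a solid edge, and the black triangle of each hexagon as a marked face. Erase the white vertices to obtain $H'$. Its unmarked faces correspond to the white vertices, and no two marked faces share an edge. All its faces are bounded by cycles, so it has no cut vertex.

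Suppose that a simple closed curve meets $H'$ in just two vertices $a,b$ and has vertices on both sides. The two arcs of such a curve lie in different faces. An arc in a marked triangle can be pushed across the edge $ab$ of that triangle into an unmarked face, without changing the vertices on either side. We can then route both arcs through white vertices. This gives a 4-cycle of $Q$ with vertices on both sides, a contradiction.

It follows that $H'$ has no 2-cut and that its parallel edges form bundles of digons. Collapsing the bundles gives a 3-connected graph $H$. A bundle with $\epsilon$ solid edges is incident with $1+\epsilon$ unmarked faces, and $Q$ contains no $K_{2,3}$, so $\epsilon\le1$. Hence $H$ is a marked graph, and the two constructions are inverse to each other.
\end{proof}

\subsection{Rooted bipartite maps}

We now draw maps in the plane and root them at a black corner of the outer face. Let $M_k$ be the ordinary GF of such maps with outer degree $2k$ and inner faces of degrees $2,4,6$. Each black vertex has weight $x$, and each inner face of degree $2l$ has weight $f_l$. Removing the edge that follows the root corner gives Tutte's equations
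\begin{equation}\label{eq:tutte}
\begin{aligned}
 M_1&=x+\sum_{l=1}^3 f_lM_l,\\
 M_k&=(1+x)M_{k-1}+\sum_{i=1}^{k-2}M_iM_{k-1-i}+\sum_{l=1}^3f_lM_{k+l-1}\qquad(k\ge2).
\end{aligned}
\end{equation}
If the $f_l$ are elements of $\mathbb{Q}[x][[z,t]]$ vanishing at $z=t=0$, these equations determine the $M_k$, by induction on the total degree in $z,t$ and then on $k$.

Define power series $r,s$ in $x,z,t$ by
\begin{equation}\label{eq:rs}
\begin{aligned}
 r&=z+xs^2+tx(1+r)^3(1+xs)^2,\\
 s&=z+r^2+t(1+r)^2(1+xs)^3.
\end{aligned}
\end{equation}
For $t=0$ this is the system for bicoloured binary trees, whose relation to 3-connected maps is explained in \cite{fps}. We set
$$
 u=1+r,\qquad w=1+xs,\qquad m=r+s-z,
$$
\begin{equation}\label{eq:N}
 N=1+3z(1+r+s)-3rs+r^3+xs^3+tu^3w^3 .
\end{equation}

\begin{lem}\label{le:tutte}
Let $f_3=t$ and
\begin{equation}\label{eq:f2}
 f_2=\frac{m}{u^2w^2}-3t(xu+w).
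\end{equation}
There is a series $f_1$, vanishing at $z=t=0$, for which
$$
 M_1=x,\qquad M_2=x+x^2+x^2z,\qquad M_3=x+3x^2\zb+x^3N.
$$
\end{lem}

\begin{proof}
We use the usual parametrization for bicoloured maps (compare \cite{fg}) and verify the solution directly. Put $\sigma=xu+w$ and $p=xuw$. Let
$$
 q=\lambda^{-1}+\sigma\lambda^{-2}+(\sigma^2+p)\lambda^{-3}+\cdots
$$
be the solution of $\lambda=1/q+\sigma+pq$. The other solution is $\tilde q=1/(pq)$, and $q+\tilde q=(\lambda-\sigma)/p$. Define
$$
 Y(q)=xq-x^2mq^2-tp^3q^3.
$$
By symmetry, the expressions
$$
 U=Y(q)+Y(\tilde q)+1+x,\qquad V=x-Y(q)Y(\tilde q)
$$
are polynomials in $\lambda$. For $\lambda=0$ the two solutions are $-1/(xu)$ and $-1/w$, and (\ref{eq:rs}) gives
$$
 Y\left(-\frac1{xu}\right)=\frac{-u-m+tu^2w^3}{u^2}=-1,\qquad
 Y\left(-\frac1w\right)=x\,\frac{-w-xm+tx^2u^3w^2}{w^2}=-x.
$$
So $U$ and $V$ have no constant term. Write $U=\lambda-f_1\lambda-f_2\lambda^2-f_3\lambda^3$. The two leading coefficients give the stated values of $f_2$ and $f_3$, and $U=\lambda$ when $z=t=0$.

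We have the identity
$$
 (Y(q)+1)(Y(q)+x)-U\,Y(q)=V.
$$
The coefficients of $\lambda^0,\lambda^{-1},\dots$ on the left therefore vanish. These are exactly the equations (\ref{eq:tutte}) for the coefficients of $Y(q)$, so $Y(q)=\sum M_k\lambda^{-k}$.

Since $\sigma-xm=1+x\zb$, we get $M_1=x$, $M_2=x(1+x\zb)$, and
$$
 M_3=x(\sigma^2+p)-2x^2m\sigma-tp^3
 =x+3x^2\zb+x^3\left(\zb^2-m^2+su+\frac{r-z}{x}-tu^3w^3\right).
$$
By (\ref{eq:rs}) we have $2tu^3w^3=u(s-z-r^2)+w\left((r-z)/x-s^2\right)$. Expanding shows that the last bracket equals $N$.
\end{proof}

\subsection{Marked 3-connected planar graphs}

\begin{thm}\label{th:T}
With $N$ and $f_2$ as in (\ref{eq:N}) and (\ref{eq:f2}), the GF of marked graphs satisfies
\begin{align}
 \Phi&=\frac{N}{\zb^3}-1-t,\label{eq:PhiN}\\
 \frac{4T_z}{x^2}&=\frac{z}{\zb}-\frac{xz^2}{1+xz}-f_2-2t-x(2t+t^2)\zb^2.\label{eq:Tz}
\end{align}
\end{thm}

\begin{proof}
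Use the weights of Lemma \ref{le:tutte}. Every map arises uniquely from a simple map by replacing each edge with a map of outer degree two; the inverse operation collapses the outermost 2-cycles. The replacement gives each edge the weight $M_1/x=1$. Hence $M_k$ is also the GF of \emph{simple} maps with face weights $f_2,f_3$. A simple map of outer degree four is either one of two paths or is bounded by a 4-cycle. By the formula for $M_2$, the ways of filling a 4-cycle have total weight $z$.

In a simple bipartite map, two 4-cycles with overlapping but non-nested interiors share two vertices of the same colour. Their union is then $K_{2,3}$ or $K_{2,4}$, and its outer boundary is a 4-cycle enclosing both. So the outermost 4-cycles have disjoint interiors. Emptying them in a map of outer degree six leaves an irreducible core.

Conversely, fill the quadrangles of such a core. The result is simple. Suppose that a 4-cycle uses a vertex inside a quadrangle and also leaves that quadrangle. Then it passes through two opposite corners, and these have a third common neighbour in the core. So the core contains a $K_{2,3}$, whose outer 4-cycle is not facial, a contradiction. The decomposition is therefore bijective, and $M_3$ counts irreducible maps of outer degree six with weight $z$ per quadrangle and $t$ per inner hexagon.

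By Whitney's theorem, a labelled 3-connected planar graph has two embeddings in the oriented sphere, and a hexagon has three black corners. So by Lemma \ref{le:bij}, $6T_t$ is the part of $M_3$ of degree at least four in $x$. At $x=0$ we have $r=z$, $s=s_0:=z\zb+t\zb^2$ and $N=\zb^3(1+t)$. This proves (\ref{eq:PhiN}).

For (\ref{eq:Tz}) we classify the fillings of a 4-cycle by their diagonals, as in \cite{ms,dgn}. A diagonal is an inner path of length two between opposite outer vertices. Diagonals with black ends and diagonals with white ends cannot coexist. Cutting along all diagonals of one kind writes a filling as a sequence of fillings without such diagonals. It follows that the fillings having a diagonal with black ends have weight $z^2/(1+z)$, and those having one with white ends have weight $xz^2/(1+xz)$.

In a filling without diagonals, the outer cycle does not bound a $K_{2,3}$ or a $K_{2,4}$. The previous decomposition therefore applies to the 4-cycles other than the outer one, and filling the core creates no diagonal. Hence
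$$
 z=f_2+\frac{z^2}{1+z}+\frac{xz^2}{1+xz}+I,
$$
where $x^2I$ counts irreducible maps bounded by a 4-cycle, other than the cycle itself and without diagonals, with inner face weights $z$ and $t$. As before, $4T_z$ is the part of $x^2I$ of degree at least four in $x$. With $r_1=s_0^2+t\zb^3$ we have
$$
 r=z+xr_1+O(x^2),\qquad s=s_0+x\left(2r_1s_0/\zb+3t\zb^2s_0\right)+O(x^2).
$$
Substituting into (\ref{eq:f2}) gives $I=2t+x(2t+t^2)\zb^2+O(x^2)$, and (\ref{eq:Tz}) follows.
\end{proof}

The second derivatives of $T$ are simple. Using (\ref{eq:rs}), the Jacobian matrix of the right-hand side of that system with respect to $(r,s)$ can be written as
\begin{equation}\label{eq:J}
 J=\begin{pmatrix}3\theta&2xs+2tx^2u^3w\\ 2r+2tuw^3&3\theta\end{pmatrix}
  =\begin{pmatrix}3\theta&2xm/w\\ 2m/u&3\theta\end{pmatrix},\qquad \theta=txu^2w^2.
\end{equation}

\begin{lem}\label{le:der}
As functions of $x,z,t$, the series $N$ and $f_2$ satisfy
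$$
 N_t=u^3w^3,\qquad N_z=3(1+r+s),\qquad \frac{\partial f_2}{\partial z}=\frac1{u^2w^2}.
$$
\end{lem}

\begin{proof}
The equations (\ref{eq:rs}) say that the polynomial (\ref{eq:N}) is stationary in $r$ and $s$. This gives the first two formulas. Next,
$$
 u^2w^2\,\frac{\partial f_2}{\partial z}=(1-3\theta)(r_z+s_z)-1-2m\left(\frac{r_z}{u}+\frac{xs_z}{w}\right).
$$
Differentiating (\ref{eq:rs}) gives $(1-3\theta)r_z=1+2xms_z/w$ and $(1-3\theta)s_z=1+2mr_z/u$. So the right-hand side equals 1.
\end{proof}

\section{Graphs with no $K_5$ minor}\label{sec:asympt}

We first locate the singularities of $T$ and bound its derivatives. We then apply Lemma \ref{le:comp} to $A$, $D$ and $F$ in turn, and finally extract coefficients.

\subsection{Estimates for marked graphs}

For non-negative values of the variables, the spectral radius of $J$ is
$$
 \Lambda=3\theta+2m\sqrt{x/(uw)}.
$$
Let $\Omega$ be the set of points with $x,t\ge0$ and $z>0$ at which $r$ and $s$ converge and $\Lambda\le1$. The entries of $J$ are series with non-negative coefficients, so a point stays in $\Omega$ when $x$ or $t$ is decreased.

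\begin{lem}\label{le:singT}
At every $(z,t)$ with $z,t>0$, the series $T$ has type $5/2$. Its radius $\xi(z,t)$ satisfies $\xi_z<0$ and $\xi_t<0$. For $x\geq0$ we have $(x,z,t)\in\Omega$ if and only if $x\le\xi(z,t)$, and then $\Lambda=1$ if and only if $x=\xi(z,t)$.
\end{lem}

\begin{proof}
Rewrite (\ref{eq:rs}) in the unknowns $r-z$ and $s-s_0$, and substitute the first equation into the second. The right-hand sides become polynomials with non-negative coefficients, divisible by $x$. The system is non-linear and strongly connected, and in its solution the coefficients of $x^n$, $n\ge1$, are positive. By the Drmota--Lalley--Woods theorem with parameters \cite[Theorem 2.33]{drmota}, the solutions of such a system have type $1/2$ with a common radius, which we call $\xi(z,t)$.

For $0<x<\xi$, the positive vector $(r_x,s_x)$ is strictly larger than its image under $J$, so $\Lambda<1$. At $x=\xi$ we have $\Lambda=1$, since otherwise the implicit function theorem would apply. Differentiate (\ref{eq:rs}) along the surface $x=\xi(z,t)$ and multiply by a positive left eigenvector of $J$. The result is a linear relation between $d\xi$, $dz$ and $dt$ with positive coefficients. Hence $\xi_z,\xi_t<0$.

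By (\ref{eq:PhiN}) and Lemma \ref{le:der}, $6T_{tt}=x^3(u^3w^3-\zb^3)$. This has type $1/2$, because the square-root terms of $r$ and $s$ both have negative coefficients. By (\ref{eq:PhiN}), (\ref{eq:Tz}) and Pringsheim's theorem, $T_t$ and $T_z$ converge for $|x|<\xi(z,t)$. So does $T$, which is dominated by $zT_z$. We may therefore integrate twice in $t$.
\end{proof}

\begin{lem}\label{le:bounds}
Let $(x,z,t)\in\Omega$ with $1\le z\le 1.2$ and $t\le0.007$. Then
$$
 x<0.05,\qquad \Phi_t\le2.61,\qquad \Phi\le0.089+2.61\,t,\qquad
 \Phi_z\le\frac{2.4}{\zb},\qquad \frac{2T_{zz}}{x^2}\le0.072.
$$
\end{lem}

\begin{proof}
From (\ref{eq:rs}) we have $x\le(r-1)/(1+r^2)^2$. This function is largest at $r=(2+\sqrt7)/3$, where it is less than $0.048$.

The condition $\Lambda\le1$ says that $3\theta\le1$ and $(1-3\theta)^2\ge J_{12}J_{21}$. Using both forms of (\ref{eq:J}), and $m\ge s$, we get
$$
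 (1-3\theta)^2\ge\max\{4\theta^2,\ 4xs^2/u,\ 4xrs\}.
$$
The first bound gives $\theta\le1/5$. The second then gives
$$
 u-\zb=xs^2+\theta u\le\frac u4\left(1-2\theta+9\theta^2\right)\le\frac u4,
$$
so $u\le4\zb/3$. The third gives $w\le1+1/(4r)\le5/4$. The function $u+u/(4(u-1))$ increases for $u\ge2$, and $4\zb/3\ge8/3$. Therefore
$$
 \frac{uw}{\zb}\le\frac43\cdot\frac{23}{20}=\frac{23}{15}.
$$
By Theorem \ref{th:T} and Lemma \ref{le:der},
$$
 \Phi_t=\left(\frac{uw}{\zb}\right)^3-1\le2.61,\qquad
 \frac{2T_{zz}}{x^2}\le\frac12\left(\frac1{\zb^2}-\frac1{u^2w^2}\right)\le\frac18\left(1-\frac{15^2}{23^2}\right)\le0.072.
$$
Moreover $1+r+s=u^2-u+\zb+tu^2w^3\le(16/9+3t)\zb^2\le1.8\,\zb^2$, and $N\ge\zb^3$. Hence
$$
 \Phi_z=\frac3{\zb}\left(\frac{1+r+s}{\zb^2}-\frac N{\zb^3}\right)\le\frac{2.4}{\zb}.
$$

It remains to show that $\Phi(x,z,0)\le0.089$. For $t=0$ write $r=z+\zb\eta$, where $0\le\eta\le1/3$. Substituting $xs^2=\zb\eta$ and $s=z+r^2$ into (\ref{eq:N}) gives
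$$
 \Phi(x,z,0)=\frac z{\zb}\,\eta(1-\eta)-\eta^3\le\frac6{11}\,\eta(1-\eta)-\eta^3.
$$
The tangent at $0.28$ gives $\eta^3\ge0.2352\,\eta-0.044$. The resulting quadratic has maximum less than $0.089$.
\end{proof}

\subsection{Singular expansions}

\begin{lem}\label{le:singK}
At every $z\in[1,1.2]$, the series $K(x,z)$ has type $5/2$. Its radius $\tau(z)$ satisfies $\tau(z)\le0.05$ and $\tau'(z)<0$. For $0<x\le\tau(z)$ we have $2K_{zz}/x^2\le0.11$.
\end{lem}

\begin{proof}
Let $\tau(z)$ be the radius of convergence of $A(x,z)$, and let $0<x<\tau(z)$. All series in (\ref{eq:A}) have non-negative coefficients, so $\Phi$ converges at $(x,z,t(x,z))$. By Lemma \ref{le:singT} this point lies in $\Omega$. If $A$ reached the value $0.11$, we would have $t<0.007$, and Lemma \ref{le:bounds} would give $A\le0.089+2.61\cdot0.007<0.11$. By continuity we conclude that $\tau(z)\le0.05$ and that, for $0\le x\le\tau(z)$,
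\begin{equation}\label{eq:Abounds}
 A\le0.11,\qquad t<0.007,\qquad e^A-1<0.117,\qquad (e^A-1)\Phi_t<0.31.
\end{equation}

Apply Lemma \ref{le:comp} with
$$
 \Psi(x,z,v)=\Phi(x,z,e^v-1-v),\qquad \Delta=1-\frac{x}{\xi(z,e^v-1-v)}.
$$
Conditions (a) and (b) follow from Lemma \ref{le:singT}, because $\tau\le\xi(z,t(\tau,z))$ and $\xi$ is strictly decreasing in each variable. Condition (c) follows from (\ref{eq:Abounds}) and the positivity of the coefficients. So $A$ and $t$ have type $3/2$, with $\tau=\xi(z,t(\tau,z))$ and $\tau'<0$.

Now consider (\ref{eq:Kzz}). Each term is analytic at the points $x\ne\tau$ of the closed disc $|x|\le\tau$, and near $\tau$ it is analytic in $z$ and $X=\sqrt{1-x/\tau(z)}$. The function $E$ has no term linear in $X$. The functions $T_{zz}$, $\Phi_z$ and $t_z$ are positive and increasing in $x$, so their coefficients of $X$ are at most zero. That of $t_z$ is non-zero, because $t_z$ has type $1/2$. Hence $K_{zz}$ has type $1/2$. Since $K$ and $K_z$ converge for $|x|<\tau(z)$, integrating twice in $z$ shows that $K$ has type $5/2$.

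Finally, $E\le0$ because $dE=-A\,dt$, and
$$
 t_z=\frac{(e^A-1)\Phi_z}{1-(e^A-1)\Phi_t}\le0.17\,\Phi_z.
$$
So (\ref{eq:Kzz}) and Lemma \ref{le:bounds} give
\[
 \frac{2K_{zz}}{x^2}\le0.072+\frac{x\zb}{3}\cdot0.17\cdot2.4^2+\frac{33}{2}x^6z^{10}
 \le0.072+0.036+10^{-5}<0.11.\qedhere
\]
\end{proof}

\begin{lem}\label{le:singB}
The series $B(x,y)$ has type $5/2$ at $y=1$. Its radius $R(y)$ satisfies $R'(1)<0$, and $xB_{xx}(x,1)<0.07$ for $0\le x\le R(1)$.
\end{lem}

\begin{proof}
Write the equation for $D$ in (\ref{eq:BD}) as $D=\Psi(x,y,D)$. Set $y=1$, and let $R$ be the radius of convergence of $D$. Note that $D(0,1)=1$. Suppose that $0<x<R$ and $D\le1.2$. Since $K_z(x,D)$ converges, we have $x\le\tau(D)\le0.05$. A 3-connected graph has at least six edges, so $K_z\le zK_{zz}/5$. Hence
$$
 \log\frac{1+D}{2}\le\frac{0.05\cdot1.44}{1.06}+\frac{1.2\cdot0.11}{5}<0.095<\log1.1 .
$$
By continuity $D(R,1)<1.2$ and $R\le\tau(D(R,1))$.

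Conditions (a) and (b) of Lemma \ref{le:comp} now follow from Lemma \ref{le:singK}, with $\Delta=1-x/\tau(v)$. Clearly $\Psi_x$ and $\Psi_y$ are positive. For complex $|x|\le R$ we have $|xD|\le0.06$, so
$$
 |\Psi_v|=|1+D|\left|1-\frac1{(1+xD)^2}+\frac{2K_{zz}(x,D)}{x^2}\right|\le2.2\,(0.132+0.11)<0.54.
$$
Thus $D$ has type $3/2$, with $R=\tau(D(R,1))$ and $R'(1)<0$. By (\ref{eq:BD}), $B_y$ has type $3/2$. Since $B$ is dominated by $yB_y$, we can integrate in $y$, and $B$ has type $5/2$.

A 3-connected graph with $n$ vertices and $\ell$ edges satisfies $n-2\le\ell-1$. Therefore $x\,\partial_x(K_z/x^2)\le zK_{zz}/x^2$, and for $0<x\le R$,
$$
 x\Psi_x\le2.2\,(0.072+1.2\cdot0.11)<0.45,\qquad xD_x=\frac{x\Psi_x}{1-\Psi_v}<1.
$$
Every graph counted by $B$ satisfies $n-1\le\ell$, so at $y=1$
\[
 xB_{xx}\le B_{xy}=\frac{x(1+D)}2+\frac{x^2D_x}{4}\le0.055+0.0125<0.07.\qedhere
\]
\end{proof}

\begin{lem}\label{le:singC}
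The series $C(x,y)$ and $G(x,y)$ have type $5/2$ at $y=1$, with radius
\begin{equation}\label{eq:rho}
 \rho(y)=R(y)\,e^{-B_x(R(y),y)}.
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma \ref{le:comp} to $F$, with $\Psi(x,y,v)=xe^{B_x(v,y)}$ and $\Delta=1-v/R(y)$. For $x\geq0$ in the disc of convergence of $F(x,1)$, the series $B_x(F,1)$ converges, so $x\le F(x,1)\le R(1)$. Hence $x_0$ and $v^*$ are finite, and (a) and (b) follow from Lemma \ref{le:singB}. Condition (c) holds because $|\Psi_v|=|FB_{xx}(F,1)|<0.07$.

So $F$ has type $3/2$ and $F(\rho(y),y)=R(y)$, which gives (\ref{eq:rho}). Integrating $C_x=F/x$ shows that $C$ has type $5/2$, and then so does $G=e^C$.
\end{proof}

\subsection{Asymptotic enumeration and limit laws}

\begin{thm}\label{th:main}
Let $g_n$, $c_n$, $b_n$ and $k_n$ be the numbers of arbitrary, connected, 2-connected and 3-connected labelled $K_5$-minor-free graphs on $n$ vertices. There are positive constants $g,c,b,k$ such that
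\begin{align*}
 g_n&\sim g\cdot n^{-7/2}\gamma^n\,n!, & c_n&\sim c\cdot n^{-7/2}\gamma^n\,n!,\\
 b_n&\sim b\cdot n^{-7/2}R(1)^{-n}\,n!, & k_n&\sim k\cdot n^{-7/2}\tau(1)^{-n}\,n!,
\end{align*}
where $\gamma=1/\rho(1)$. The constants $\gamma$, $R(1)$ and $\tau(1)$ are determined by the equations in the appendix.
\end{thm}

\begin{proof}
Apply (\ref{eq:transfer}) with $\alpha=5/2$ to the series in Lemmas \ref{le:singK}, \ref{le:singB} and \ref{le:singC}.
\end{proof}

\begin{thm}\label{th:laws}
Choose a $K_5$-minor-free graph on $n$ labelled vertices uniformly at random. Its number of components, minus one, converges in distribution to a Poisson law with parameter $\nu=C(\rho(1),1)$. In particular, the probability that it is connected tends to $e^{-\nu}$.

Its number of edges is asymptotically normal, with mean asymptotic to $\kappa_1n$ and variance asymptotic to $\kappa_2n$. Here $\kappa_1$ and $\kappa_2$ are the first two derivatives of $-\log\rho(e^\beta)$ at $\beta=0$, and both are positive.
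\end{thm}

\begin{proof}
If $\omega>0$ marks components, the GF is $e^{\omega C(x,1)}$. By Lemma \ref{le:singC} its $n$-th coefficient is asymptotic to $\omega e^{\omega\nu}c_n/n!$. So the probability generating function of the number of components tends to $\omega e^{(\omega-1)\nu}$.

The second statement follows from (\ref{eq:transfer}) and the quasi-powers theorem \cite[Theorem IX.8]{fs}, once we know that $\kappa_2>0$. We already have $\kappa_1>0$ from Lemma \ref{le:comp}. Put
$$
 \varphi(a,\beta)=B_x(e^a,e^\beta)-a,
$$
defined on the convex set where the series converges. For $\beta$ near $0$ we have $\varphi_a<0$, by Lemma \ref{le:singB} and continuity. So (\ref{eq:rho}) says that $-\log\rho(e^\beta)=\min_a\varphi(a,\beta)$. The edge and the triangle contribute $e^{a+\beta}+e^{2a+3\beta}/2$ to $\varphi$, which is strongly convex on bounded sets. All other terms are convex. Hence the minimum is strongly convex in $\beta$ near $0$, and $\kappa_2>0$.
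\end{proof}

\section{Concluding remarks}

In the terminology of \cite{gnr}, the class of $K_5$-minor-free graphs falls under case (2.1) of their main theorem, as does the class of planar graphs.

Theorems \ref{th:K} and \ref{th:T} are exact for every edge weight, but we have verified the hypotheses of Lemma \ref{le:comp} for networks and connected graphs only at $y=1$. Counting graphs with an arbitrary prescribed edge density would require the corresponding inequalities for all $y>0$. We have not proved these.

\section*{Appendix}

\subsection*{Equations for the growth constants}

Consider the two equations (\ref{eq:rs}) together with
\begin{equation}\label{eq:crit}
 3\theta+2m\sqrt{x/(uw)}=1,\qquad t=e^A-1-A,\qquad \zb^3e^A=N,
\end{equation}
in positive unknowns $x,r,s,t,A$ with $A\le0.11$. For each $z\in[1,1.2]$, the proof of Lemma \ref{le:singK} provides a solution with $x=\tau(z)$. It is the only one. Indeed, given any solution, iterating (\ref{eq:rs}) shows that the two series converge at $(x,z,t)$ to values not exceeding $r$ and $s$. If the vector $d$ of differences were non-zero, both its entries would be positive, and strict convexity would give $d<Jd$. This contradicts $\Lambda=1$. Hence $x=\xi(z,t)$. The increasing map $a\mapsto\Phi(x,z,e^a-1-a)$ is a contraction of $[0,A]$ that fixes $A$. So $A=A(x,z)$ and $x=\tau(z)$.

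The pair $(x,z)=(R,D(R,1))$, where $R=R(1)$, is singled out by the further equation
\begin{equation}\label{eq:net}
 \log\frac{\zb}{2}=\frac{xz^2}{1+xz}+\frac{2K_z}{x^2},
\end{equation}
in which $K_z$ is given explicitly by (\ref{eq:Kz}) and (\ref{eq:Tz}). To see this, take a solution with $x=\tau(z)$, and let $\Psi$ be as in Lemma \ref{le:singB}. Since $\Psi$ increases with $x$, we have $D(x',1)<z$ whenever $x'<x$ and $x'\le R$. As $\tau$ is decreasing, this rules out $R<x$. Hence $x\le R$ and $z\ge D(R,1)$. Now $\Psi(x,1,\cdot)$ is a contraction of $[1,z]$, so $z=D(x,1)$, and therefore $x=R$.

Finally, by \cite[Section 2]{gnr}, with $z=D(x,1)$,
$$
 B(x,1)=K(x,z)-\frac{xz}2+\frac{\log(1+xz)}2+\frac{x^2}2\left(z+\frac{z^2}2-\zb\log\frac{\zb}2\right).
$$
The right-hand side is stationary in $z$, by (\ref{eq:BD}). So (\ref{eq:rho}) gives
\begin{equation}\label{eq:gamma}
 \gamma=\frac1x\exp\left(K_x(x,z)-\frac{xz^2}{2(1+xz)}+x\left(z+\frac{z^2}2-\zb\log\frac{\zb}2\right)\right)
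\end{equation}
at the solution of (\ref{eq:rs}), (\ref{eq:crit}) and (\ref{eq:net}).

\subsection*{Numerical values}

The following values are ordinary numerical approximations, without certified error bounds. For $z=1$, Equations (\ref{eq:rs}) and (\ref{eq:crit}) give $\tau(1)\approx0.04630$. With $z$ unknown and (\ref{eq:net}) added, the solution is
$$
 R\approx0.037382,\quad z\approx1.09198,\quad r\approx1.6726,\quad s\approx3.929,\quad
 t\approx0.003688,\quad A\approx0.08467,
$$
and at this point $2K_z/x^2\approx0.00214$.

The term $K_x$ in (\ref{eq:gamma}) is determined by (\ref{eq:K}), but a rough bound suffices here. A graph counted by $K$ has between $3n/2$ and $3n$ edges, so $zK_z/3\le xK_x\le2zK_z/3$. This places $K_x$ between $1.4\cdot10^{-5}$ and $3\cdot10^{-5}$. The exponent in (\ref{eq:gamma}) is then approximately $0.0382$, and $\gamma\approx27.79$.

\end{document}
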